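# Projectivity of Bridgeland moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bayer–Macrì class on a moduli space of Bridgeland semistable objects is ample whenever the stability condition has a mass–Hom bound. In characteristic zero it follows that all moduli spaces for the distinguished component of stability conditions on any projective scheme, or projective family, are projective. This answers a question of Li, Liu, Liu, Macrì, Perry, Stellari and Zhao. No assumption is made on the class, on genericity of the stability condition, or on the singularities of the moduli space.

## 1. Introduction

Moduli spaces $M_\sigma(v)$ of Bridgeland semistable objects have no known general GIT construction. They are obtained as proper algebraic spaces [AHH, B+]. Bayer and Macrì [BM] constructed a natural divisor class $\ell_\sigma$ on them, of positive degree on every curve. This does not imply ampleness, and projectivity has remained open in general.

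### Previous results

Projectivity was known in special situations. The main ones are these.

* **Reduction to quivers.** King's construction [Ki] applies on $\mathbb P^2$ [ABCH], on del Pezzo surfaces of Picard rank two [AM], and to the Euler stability conditions on $\mathbb P^n$ [Mu].
* **Special geometry.** Projectivity holds for generic stability conditions on abelian, K3 and Enriques surfaces [MYY, BM, Nu], and for primitive classes and generic stability conditions on Kuznetsov components of cubic fourfolds [B+].
* **Special stability conditions.** On an arbitrary surface, it holds in the Gieseker chamber and on the wall giving the Uhlenbeck space [Ta].
* **Mild singularities.** It holds when the moduli space is $\mathbb Q$-factorial and klt [VP].

In 2026, Li [Li] constructed stability conditions on all smooth complex projective varieties. Li, Liu, Liu, Macrì, Perry, Stellari and Zhao [L+] constructed a distinguished component $\operatorname{Stab}^\dagger_H$ for projective schemes and families, with proper moduli spaces in characteristic zero. They call the projectivity of these spaces "an important outstanding question", and ask under which assumptions $\ell_\sigma$ gives it [L+, §1].

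### New results

Write $\hom=\dim\operatorname{Hom}$. The *mass* $m(E)$ is the sum of $|Z|$ over the Harder–Narasimhan factors of $E$. Following Halpern-Leistner and Robotis [HR], a stability condition has a *mass–Hom bound* if for every perfect object $G$ there is $\kappa_G>0$ such that
$$\hom(G,E)\le \kappa_G\, m(E)\qquad\text{for all }E.$$
Throughout, $k$ is an algebraically closed field of characteristic zero.

**Theorem A.** *Let $\sigma$ be a numerical stability condition with a mass–Hom bound on a smooth proper dg category over $k$. For every class $v$, the class $\ell_\sigma$ is ample on $M_\sigma(v)$. In particular, $M_\sigma(v)$ is a projective scheme.*

**Theorem B.** *Let $X\to\Sigma$ be a flat projective family as in [L+, Theorem 1.1], with $\Sigma$ a noetherian $\mathbb Q$-scheme, and let $\sigma\in\operatorname{Stab}^\dagger_H(D^b(X)/\Sigma)$. For every $v$, the class $\ell_\sigma$ is ample on each geometric fibre of $M_\sigma(v)\to\Sigma$, and this proper morphism has a relatively ample line bundle.*

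Theorem B is unconditional. It includes every projective scheme, possibly singular, over a field of characteristic zero.

**Corollary C.** *Over $\mathbb C$, all $M_\sigma(v)$ are projective when $\sigma$ lies in a connected component of numerical stability conditions containing one of the following:*

1. *the tilt stability conditions $\sigma_{B,\omega}$ on any smooth projective surface;*
2. *the double-tilt stability conditions on $\mathbb P^3$;*
3. *the Gepner stability conditions of [ALT] on the Kuznetsov component of any smooth Fano hypersurface, or on any smooth Calabi–Yau hypersurface.*

We also obtain a converse to Li's existence theorem.

**Corollary D.** *A smooth proper variety over $k$ is projective if and only if it has a numerical stability condition with a mass–Hom bound for which all skyscraper sheaves of points are stable of the same phase.*

Halpern-Leistner and Robotis conjecture that the mass–Hom bound always holds on a smooth proper category. We do not prove this. It is the same hypothesis under which they construct the moduli spaces.

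### The idea

The argument has parallels with Mu's treatment of Euler stability [Mu]. There the central charge is built from the twisted Euler characteristic $\chi_t$ and its derivative, and objects are followed as the twist $t$ runs from $-\infty$ to $+\infty$. To bound the subobjects of a fixed object, Mu rotates the usual heart by a quarter turn. In the rotated heart the central charge controls dimension vectors [Mu, Proposition 3.6 and Lemma 4.1].

We twist in the direction of the *base* of a family. For a family $\mathcal E$ over a pointed curve $(C,o)$, consider
$$N_t=R\Gamma(C,\mathcal E(t\,o)).$$
Then $Z(N_t)$ is a linear Hilbert polynomial with derivative $Z(v)$. Its component perpendicular to this derivative is $\ell_\sigma\cdot C$.

We work in the heart in which $v$ has phase $1/2$, a quarter turn from the heart used in [BM]. For $t\ll0$, the object $N_t[1]$ lies in this heart and is filtered by quotients of the single fibre $\mathcal E_o$. The nontrivial quotients have total mass $O(\ell_\sigma\cdot C)$, with a constant independent of the curve and its genus. The mass–Hom bound, which replaces Mu's dimension vectors, turns this into a lower bound for Seshadri constants. As in Kollár's approach to projectivity [Ko], we finish with the Nakai–Moishezon criterion.

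## 2. Set-up

We treat two settings together.

**(I)** $\mathcal D=\operatorname{Perf}(R)$ for a smooth proper dg algebra $R$ over $k$. Every object is perfect. A family over a smooth curve $C$ is an $R\otimes\mathcal O_C$-module that is perfect over $\mathcal O_C$.

**(II)** $\mathcal D=D^b(X)$ for a projective $k$-scheme $X$. Perfect objects are perfect complexes. A family over a smooth curve $C$ is an object of $D^b(X\times C)$.

Let $\sigma=(Z,\mathcal P)$ be a stability condition satisfying the support property for a class map $\operatorname{cl}:K_0(\mathcal D)\to\Lambda$, where $\Lambda$ is a lattice of finite rank with a fixed norm. The support property gives $c_0,\mu>0$ with
$$\|\operatorname{cl}(E)\|\le c_0\,m(E),\qquad m(E)\ge\mu\qquad(E\ne0).\tag{1}$$

In §§2–4 we assume the following.

* **(N)** $\sigma$ is numerical: there are perfect objects $G_1,\dots,G_r$ such that the integers $\chi(G_a,-)$ determine $\operatorname{cl}$ on $K_0(\mathcal D)$.
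* **(H)** $\sigma$ has a mass–Hom bound.
* **(M)** For each class $v$ and each phase, the semistable objects form an open substack $\mathcal M(v)$ of the stack of objects. It is algebraic, of finite type, with affine diagonal, and has a proper good moduli space $q:\mathcal M(v)\to M(v)$.

In setting (I), conditions (N) and (H) imply (M) by [HR, Theorem 2.35]. In setting (II), all three hold on $\operatorname{Stab}^\dagger_H$ by [L+, Theorems 1.1 and 1.3, Remark 1.2].

We use the standard description of these spaces. Closed points of $\mathcal M(v)$ are polystable objects, and $k$-points of $M(v)$ are S-equivalence classes [AHH, §7]. The stack of stable objects is a $\mathbb G_m$-gerbe over an algebraic space [Lie, TV]. By uniqueness of good moduli spaces, that space is the stable locus of $M(v)$. Thus the fibre of $q$ over a stable point is $B\mathbb G_m$.

### The heart

Rotating $\sigma$ changes neither masses nor moduli spaces. **From now on the phase under consideration is $1/2$**, so $Z(v)=i|Z(v)|$. Put $\mathcal A=\mathcal P(0,1]$.

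If $E\in\mathcal P(\tfrac12)$, its subobjects in $\mathcal A$ lie in $\mathcal P(0,\tfrac12]$, and its quotients lie in $\mathcal P[\tfrac12,1]$. Summing over Harder–Narasimhan factors gives
$$\begin{aligned}
F\in\mathcal P(0,\tfrac12]:&\qquad \operatorname{Re}Z(F)\ge0,\qquad m(F)\le \operatorname{Im}Z(F)+\operatorname{Re}Z(F),\\
Q\in\mathcal P[\tfrac12,1]:&\qquad \operatorname{Re}Z(Q)\le0,\qquad m(Q)\le \operatorname{Im}Z(Q)-\operatorname{Re}Z(Q).
\end{aligned}\tag{2}$$
In either case, the real part vanishes only if the object lies in $\mathcal P(\tfrac12)$.

**Lemma 2.1.** *For every $S\in\mathcal D$ there is $\kappa_S>0$ such that $\hom(S,Q)\le\kappa_S\,m(Q)$ for all $Q\in\mathcal A$.*

*Proof.* In setting (I) this is (H). In setting (II), choose an embedding $\iota:X\hookrightarrow\mathbb P^n$. The objects $\mathcal O_X(i)$ for $0\le i\le n$ have phases bounded below. So there is $a$ such that $R\Gamma(Q(-i))$ lies in degrees $\ge -a$ for all these $i$ and all $Q\in\mathcal A$.

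By Beilinson's resolution, $\iota_*Q$ is an iterated extension of the objects $R\Gamma(Q(-i))\otimes\Omega^i(i)[i]$. Hence every $Q\in\mathcal A$ has cohomology sheaves only in degrees $\ge-a-n$.

Truncating a locally free resolution of $S$ gives a perfect complex $G$ and a map $G\to S$ whose cone lies in degrees $<-a-n$. Then $\operatorname{Hom}(S,Q)$ injects into $\operatorname{Hom}(G,Q)$, and (H) applies. ∎

### The Bayer–Macrì class

We recall why $\ell_\sigma$ is represented by an $\mathbb R$-line bundle on $M(v)$. Let
$$W=\Big\{w\in\mathbb Z^r:\ \sum_a w_a\,\chi(G_a,S)=0\ \text{ for all }S\in\mathcal P(\tfrac12)\Big\}.$$
By (N), we can write $\operatorname{Re}Z=\sum_a b_a\chi(G_a,-)$ with $b\in\mathbb R^r$. This functional vanishes on $\mathcal P(\tfrac12)$. The equations defining $W$ have integer coefficients, so $b\in W\otimes\mathbb R$.

Let $\mathcal U$ be the universal family. For $w\in W$, consider the line bundle
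$$\bigotimes_a\big(\det R\operatorname{Hom}(G_a,\mathcal U)\big)^{\otimes w_a}$$
on $\mathcal M(v)$. A polystable object $\bigoplus S_i^{\oplus n_i}$ has automorphism group $\prod GL_{n_i}$. The $i$-th factor acts on the fibre through the power $\sum_a w_a\chi(G_a,S_i)=0$ of the determinant.

A line bundle on which the stabilizers of closed points act trivially descends to the good moduli space [Al, Theorem 10.3]. We obtain a homomorphism $\lambda:W\to\operatorname{Pic}M(v)$, and set
$$\ell=\lambda(b)\in\operatorname{Pic}(M(v))\otimes\mathbb R.$$

Let $\mathcal E$ be a family in $\mathcal M(v)$ over a smooth connected projective curve $C$, and write $p_*$ for derived pushforward along $C$. Apply Riemann–Roch to the complexes $R\operatorname{Hom}(G_a,\mathcal E)$ on $C$. The genus terms cancel because $\operatorname{Re}Z(v)=0$, and we get
$$\ell\cdot C=\sum_a b_a\,\chi(G_a,p_*\mathcal E)=\operatorname{Re}Z(p_*\mathcal E).\tag{3}$$
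Thus $\ell$ is $|Z(v)|$ times the class $\ell_\sigma$ of [BM]. Our normalization is additive under direct sums.

**Lemma 2.2.** *Let $\Gamma$ be an integral projective curve with a morphism to $M(v)$. There is a finite surjection $C\to\Gamma$, with $C$ smooth and connected, such that $C\to M(v)$ lifts to $\mathcal M(v)$.*

*Proof.* Since $q$ is surjective and of finite type, the generic point lifts over a finite extension $K$ of $k(\Gamma)$. The lift extends over all but finitely many points of the smooth projective model of $K$.

By semistable reduction for good moduli spaces [AHH, Theorem A.8], the lift extends at some point above each missing point after a further finite extension. Take a finite Galois extension of $K$ containing all these extensions. The Galois group acts transitively on the points above each missing point, so the lift now extends at every point. The local extensions glue. ∎

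## 3. The estimate on a curve

Fix a smooth connected projective curve $C$ and a family $\mathcal E$ whose fibres $\mathcal E_c$ lie in $\mathcal P(\tfrac12)$ and have class $v\neq 0$. Define the exact functor
$$N:D^b(C)\to\mathcal D,\qquad N(L)=p_*(\mathcal E\otimes L).$$
Then $N(\mathcal O_c)=\mathcal E_c$.

For each $T\in\mathcal D$ there are complexes $K_T,K^T\in D^+_{\mathrm{coh}}(C)$ such that, for all $L\in D^b(C)$,
$$\begin{aligned}
R\operatorname{Hom}(T,N(L))&=R\Gamma(C,K_T\otimes L),\\
R\operatorname{Hom}(N(L),T)&=R\Gamma(C,K^T\otimes L^\vee\otimes\omega_C)[1].
\end{aligned}\tag{4}$$
In setting (II), take the pushforwards to $C$ of $R\mathcal Hom(p^*T,\mathcal E)$ and $R\mathcal Hom(\mathcal E,p^*T)$. Then (4) is adjunction and Grothendieck duality for $p:X\times C\to X$. In setting (I), take $K_T=R\operatorname{Hom}_R(T,\mathcal E)$ and $K^T=(K_{\mathbb S^{-1}T})^\vee$, where $\mathbb S$ is the Serre functor.

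Taking $L=\mathcal O_c$ in (4) shows that the derived fibres of $K_T$ and $K^T$ at $c$ are $R\operatorname{Hom}(T,\mathcal E_c)$ and $R\operatorname{Hom}(\mathcal E_c,T)$.

Any $K\in D^+_{\mathrm{coh}}(C)$ has universal coefficient sequences
$$0\to\mathcal H^i(K)\otimes k(c)\to H^i(K\otimes^L k(c))\to\operatorname{Tor}_1(\mathcal H^{i+1}(K),k(c))\to0.\tag{5}$$
These imply the following fact.

$(*)$ *If all derived fibres of $K$ lie in degrees $\ge a$, then so does $K$, and $\mathcal H^a(K)$ is locally free. Consequently, for a line bundle $L$, the group $H^i(C,K\otimes L)$ vanishes if $i<a$. It also vanishes if $i=a$ and $\deg L\ll0$.*

The first part of the next lemma is a form of the Positivity Lemma of [BM].

**Lemma 3.1.** *Let $L$ denote a line bundle on $C$.*

1. *$N(L)\in\mathcal P[-\tfrac12,\tfrac12]$. In particular $\ell\cdot C\ge0$.*
2. *For fixed $T\in\mathcal A$, we have $\operatorname{Hom}(T,N(L))=0$ if $\deg L\ll0$, and $\operatorname{Hom}(N(L)[1],T)=0$ if $\deg L\gg0$.*

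*Proof.* If $T\in\mathcal P(>\tfrac12)$, the fibres of $K_T$ lie in degrees $\ge1$. So $\operatorname{Hom}(T,N(L))=0$ by (4) and $(*)$. If $T\in\mathcal P(<-\tfrac12)$, the fibres of $K^T$ lie in degrees $\ge2$, so $\operatorname{Hom}(N(L),T)=0$. This gives the phase bound, and the inequality follows from (3).

If $T\in\mathcal A$, the fibres of $K_T$ and $K^T$ lie in degrees $\ge0$. The two groups in part 2 are $H^0(C,K_T\otimes L)$ and $H^0(C,K^T\otimes L^\vee\otimes\omega_C)$. Apply $(*)$. ∎

Fix a point $o\in C$ and put $N_j=N(\mathcal O_C(j\,o))$. The eventual vanishing in the next proof is analogous to that of Abramovich and Polishchuk [AP], but it does not require a noetherian heart.

**Lemma 3.2.** *For $n\gg0$, the object $N_{-n}[1]$ lies in $\mathcal A$. It has a finite filtration in $\mathcal A$ whose factors $Q_j$ are quotients of $\mathcal E_o$. The numbers $d_j=-\operatorname{Re}Z(Q_j)$ are nonnegative, and*
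$$\sum_j d_j=\ell\cdot C.$$

*Proof.* By Lemma 3.1(1), the only possibly nonzero cohomology objects of $N_j$ with respect to $\mathcal A$ are
$$A_j=H^0_{\mathcal A}(N_j)\in\mathcal P(0,\tfrac12],\qquad B_j=H^1_{\mathcal A}(N_j)\in\mathcal P[\tfrac12,1].$$
The triangle $N_{j-1}\to N_j\to\mathcal E_o$ gives an exact sequence
$$0\to A_{j-1}\to A_j\to\mathcal E_o\to B_{j-1}\to B_j\to0.$$
Put $F_j=A_j/A_{j-1}\subset\mathcal E_o$ and
$$Q_j=\mathcal E_o/F_j=\ker(B_{j-1}\to B_j).$$

*We show that $A_j=0$ for $j\ll0$.* By (1) and (2), the additive function $\operatorname{Im}Z+\operatorname{Re}Z$ is nonnegative on each $A_j$, and is at least $\mu$ on each nonzero $F_j$. So only finitely many $F_j$ with $j\le0$ are nonzero. Hence there is $T\in\mathcal A$ with $A_j\cong T$ for all $j\ll0$. For such $j$,
$$\operatorname{Hom}(T,T)\cong\operatorname{Hom}(T,A_j)=\operatorname{Hom}(T,N_j).$$
The last group vanishes for $j\ll0$ by Lemma 3.1(2). Thus $T=0$.

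*We show that $B_j=0$ for $j\gg0$.* The function $\operatorname{Im}Z-\operatorname{Re}Z$ is nonnegative on each $B_j$, and is at least $\mu$ on each nonzero $Q_j$. So there is $T'\in\mathcal A$ with $B_j\cong T'$ for all $j\gg0$. For such $j$,
$$\operatorname{Hom}(T',T')\cong\operatorname{Hom}(B_j,T')=\operatorname{Hom}(N_j[1],T').$$
Lemma 3.1(2) gives $T'=0$.

Choose $n$ with $A_{-n}=0$ and $B_n=0$. Then $N_{-n}[1]=B_{-n}$. The surjections $B_{-n}\to\cdots\to B_n=0$ filter this object with factors $Q_j$, for $-n<j\le n$. We have $d_j\ge0$ by (2). Since $Z(\mathcal E_o)$ is purely imaginary, $\operatorname{Re}Z(N_j)$ does not depend on $j$. Therefore
$$\sum_jd_j=\operatorname{Re}Z(N_{-n})=\operatorname{Re}Z(N_0)=\ell\cdot C.\qquad∎$$

Define
$$\delta=\min\Big(\{1\}\cup\big\{\,|\operatorname{Re}Z(u)|:\ u\in\Lambda,\ \|u\|\le c_0(|Z(v)|+1),\ \operatorname{Re}Z(u)\ne0\,\big\}\Big).$$
This is the minimum of a finite set of positive numbers. It depends only on $\sigma$ and $v$. For a stable object $S$ of phase $\tfrac12$, put
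$$\varepsilon_S=\frac{1}{\kappa_S\,(1+|Z(v)|/\delta)}>0.$$

**Proposition 3.3.** *Let $S$ be stable of phase $\tfrac12$. Suppose that some fibre $\mathcal E_o$ is stable and not isomorphic to $S$. Let $\Delta\subset C$ be an effective divisor with $\mathcal E|_\Delta\cong S\otimes_k\mathcal O_\Delta$. Then*
$$\ell\cdot C\ \ge\ \varepsilon_S\deg\Delta.$$

*Proof.* Apply Lemma 3.2 at the point $o$. We bound $\hom(S,N_{-n}[1])$ from both sides. Note that $\operatorname{Hom}(S,\mathcal E_o)=0$, since these are non-isomorphic stable objects of the same phase.

*Lower bound.* By $(*)$, the complex $K_S$ lies in degrees $\ge0$ and $\mathcal H^0(K_S)$ is locally free. By (5), the fibre of this sheaf at $o$ embeds in $\operatorname{Hom}(S,\mathcal E_o)=0$. So $\mathcal H^0(K_S)=0$, and $\operatorname{Hom}(S,N(L))=0$ for every line bundle $L$.

We have $N(\mathcal O_\Delta)\cong S^{\oplus\deg\Delta}$. Applying $\operatorname{Hom}(S,-)$ to the triangle
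$$N(\mathcal O_C(\Delta-n\,o))\to S^{\oplus\deg\Delta}\to N_{-n}[1]$$
gives
$$\deg\Delta\le\hom(S,N_{-n}[1]).\tag{6}$$

*Upper bound.* We claim that for every $j$,
$$\hom(S,Q_j)\le d_j/\varepsilon_S.\tag{7}$$
If $Q_j=0$ or $F_j=0$, then $Q_j$ is $0$ or $\mathcal E_o$, and the left side is zero.

Suppose both are nonzero. If $d_j=0$, then $F_j$ and $Q_j$ lie in $\mathcal P(\tfrac12)$ by (2), contradicting the stability of $\mathcal E_o$. So $d_j>0$. Since $\operatorname{Im}Z(Q_j)\le|Z(v)|$, inequality (2) also gives
$$m(Q_j)\le|Z(v)|+d_j.$$
If $d_j\le1$, then $\|\operatorname{cl}(Q_j)\|\le c_0(|Z(v)|+1)$ by (1), and so $d_j\ge\delta$. If $d_j>1$, then again $d_j\ge\delta$. By Lemma 2.1,
$$\hom(S,Q_j)\le\kappa_S\,(|Z(v)|+d_j)\le\kappa_S\,(1+|Z(v)|/\delta)\,d_j.$$
This proves (7).

The function $\hom(S,-)$ is subadditive in short exact sequences. Combining (6), (7) and Lemma 3.2,
$$\deg\Delta\le\sum_j\hom(S,Q_j)\le\frac{1}{\varepsilon_S}\sum_jd_j=\frac{\ell\cdot C}{\varepsilon_S}.\qquad∎$$

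## 4. Ampleness

By Lemmas 2.2 and 3.1(1), the class $\ell$ is nef. Proposition 3.3 bounds its Seshadri constants at stable points.

**Proposition 4.1.** *Let $g:\Gamma\to M(v)$ be a nonconstant morphism from an integral projective curve. Let $y\in\Gamma$ be a closed point such that $g(y)=[S]$ with $S$ stable. Then*
$$\deg g^*\ell\ \ge\ \varepsilon_S\operatorname{mult}_y\Gamma.$$

*Proof.* Choose a cover $C\to\Gamma$ of degree $e$ and a family $\mathcal E$ as in Lemma 2.2. Let $\Delta$ be the scheme-theoretic fibre over $y$. The multiplicity of $\Gamma$ at $y$ is the length of the fibre of its normalization over $y$. Hence $\deg\Delta=e\operatorname{mult}_y\Gamma$.

The map $\Delta\to\mathcal M(v)$ factors through $q^{-1}([S])=B\mathbb G_m$. Line bundles on the finite scheme $\Delta$ are trivial, so $\mathcal E|_\Delta\cong S\otimes_k\mathcal O_\Delta$.

The stable locus is open and $g$ is nonconstant. So a general fibre of $\mathcal E$ is stable and not isomorphic to $S$. Proposition 3.3 gives
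$$e\deg g^*\ell\ge\varepsilon_S\,e\operatorname{mult}_y\Gamma.\qquad∎$$

We use the Nakai–Moishezon criterion of Fujino and Miyamoto [FM, Theorem 1.6]. It says that if an $\mathbb R$-line bundle $\ell$ on a proper algebraic space over $k$ satisfies $\ell^{\dim Y}\cdot Y>0$ for every integral closed subspace $Y$ of positive dimension, then the space is a projective scheme and $\ell$ is ample.

**Theorem 4.2.** *In setting (I) or (II), assume (N), (H) and (M). Then $\ell$ is ample on $M(v)$ for every $v$.*

*Proof.* We argue by induction on $\lfloor|Z(v)|/\mu\rfloor$.

Consider the decompositions $v=v_1+v_2$ into classes of nonzero objects of $\mathcal P(\tfrac12)$. By (1) there are finitely many, and each satisfies $|Z(v_i)|\le|Z(v)|-\mu$. So the theorem holds for $v_1$ and $v_2$.

Good moduli spaces are compatible with products and are universal for maps to algebraic spaces [Al]. Direct sum therefore induces proper morphisms
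$$s:M(v_1)\times M(v_2)\to M(v).$$
The union of their images is the strictly semistable locus. Determinants are multiplicative in direct sums, so
$$s^*\ell=\operatorname{pr}_1^*\ell+\operatorname{pr}_2^*\ell.$$
This class is ample by induction. In particular $s$ contracts no curve, and so $s$ is finite.

Let $Y\subset M(v)$ be an integral closed subspace of dimension $d\ge1$. We show that $\ell^d\cdot Y>0$.

*Case 1: $Y$ contains no stable point.* Since $Y$ is irreducible, it lies in the image of one of the maps $s$. Some subvariety $Y'\subset M(v_1)\times M(v_2)$ then maps finitely onto $Y$, and
$$\deg(Y'/Y)\,(\ell^d\cdot Y)=(s^*\ell)^d\cdot Y'>0.$$

*Case 2: $Y$ meets the stable locus.* By Chow's lemma there is a birational morphism $f:Y'\to Y$ with $Y'$ a projective variety. Choose a smooth point $y\in Y'$ at which $f$ is a local isomorphism and whose image is a stable point $[S]$.

Let $\beta:\widetilde Y\to Y'$ be the blow-up at $y$, with exceptional divisor $D$. We claim that
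$$\eta=\beta^*f^*\ell-\varepsilon_SD$$
is nef. It has positive degree on curves in $D\cong\mathbb P^{d-1}$. Any other integral curve is the strict transform of a curve $\Gamma\subset Y'$, and $\eta$ has degree
$$f^*\ell\cdot\Gamma-\varepsilon_S\operatorname{mult}_y\Gamma$$
on it. If $y\notin\Gamma$, this is nonnegative because $\ell$ is nef. If $y\in\Gamma$, then $f|_\Gamma$ is nonconstant and Proposition 4.1 applies. This proves the claim.

By Kleiman's theorem, $\eta^d\ge0$. Since $\eta^d=\ell^d\cdot Y-\varepsilon_S^d$, we obtain
$$\ell^d\cdot Y\ge\varepsilon_S^d>0.$$

The Nakai–Moishezon criterion completes the induction. ∎

Theorem A follows, because (M) is a consequence of (N) and (H) in setting (I).

## 5. Families and applications

A mass–Hom bound holds on a whole connected component of the stability manifold once it holds at one point. Indeed, two points of a component are at finite distance in Bridgeland's metric [Br, §8], so their mass functions agree up to a bounded factor.

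### Proof of Theorem B

By [L+, Theorem 1.1] and [B+, AHH], the relative stacks of semistable objects are of finite type and have good moduli spaces proper over $\Sigma$. These commute with base change, so (M) holds on every geometric fibre.

The class map for $\operatorname{Stab}^\dagger_H$ records the Hilbert polynomial under an embedding $X\subset\mathbb P^n_\Sigma$. Thus (N) holds with $G_a=\mathcal O(-a)$ for $0\le a\le n$. The vector $b$ of §2 can be chosen independently of the fibre.

*The mass–Hom bound on geometric fibres.* Let $x\in\Sigma$ have residue field $K$. By the construction of the distinguished component, $\sigma_x$ is joined by a path to a point of $\operatorname{Stab}^\dagger_H(D^b(X_x))$. So it has a mass–Hom bound by [L+, Theorem 1.3], which holds over any field.

Base change to $\overline K$ preserves classes and Harder–Narasimhan filtrations, and the resulting stability condition is Galois invariant [B+, §14]. An object $E$ over $\overline K$ is defined over a finite Galois extension of $K$, say of degree $e$. Its restriction of scalars $E_0$ to $K$ becomes, over $\overline K$, the direct sum of $e$ conjugates of $E$. For a perfect $G$ over $K$ we get
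$$e\hom(G_{\overline K},E)=\hom_K(G,E_0)\le\kappa_G\,m(E_0)=e\,\kappa_G\,m(E).$$
By the same construction, every perfect complex over $\overline K$ is a direct summand of some $G_{\overline K}$. Hence (H) holds on the geometric fibre, and Theorem 4.2 shows that $\ell$ is ample there.

*A relatively ample line bundle.* Define $W$ as in §2, imposing the equations for all semistable objects of phase $\tfrac12$ on all geometric fibres. The same descent argument gives $\lambda:W\to\operatorname{Pic}M_\sigma(v)$, with $b\in W\otimes\mathbb R$ and $\ell=\lambda(b)$.

Fix $x\in\Sigma$. The ample cone of the geometric fibre is open. So $b$ lies in the interior of a rational polytope $\Pi_x\subset W\otimes\mathbb R$ whose vertices give ample classes on that fibre.

For a proper algebraic space over a noetherian scheme, a line bundle that is ample on one fibre is relatively ample over a neighbourhood of that point [SP]. So there is an open set $U_x\ni x$ over which all vertices of $\Pi_x$ give relatively ample classes. The same then holds for all rational points of $\Pi_x$.

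Finitely many of the $U_x$ cover $\Sigma$. The intersection of the corresponding polytopes is a neighbourhood of $b$, so it contains a rational point $w$. A positive multiple of $\lambda(w)$ is a relatively ample line bundle. ∎

### Proof of Corollary C

By Theorem A, it suffices to find one point with a mass–Hom bound in each component.

1. The conditions $\sigma_{B,\omega}$ form a connected family [MS, Theorem 6.10]. The tilt stability conditions attached to a polarization have a mass–Hom bound by [L+, §1.3 and §7].

2. The heart of an Euler stability condition on $\mathbb P^3$ has finite length and four simple objects. Their central charges lie in a strictly convex cone. So the length of an object $E$ of the heart, and hence $\sum_i\hom(G,E[i])$ for fixed $G$, is at most a constant times $|Z(E)|$. Summing over cohomology objects gives a mass–Hom bound. By [Mu, Proposition 3.6], this stability condition is a rotation of a double-tilt stability condition. The double-tilt conditions form a connected family [BMS, Proposition 8.10].

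3. The bound is part of [ALT, Theorem 1.2]. ∎

### Proof of Corollary D

If $X$ is projective, such a stability condition exists by [L+, Theorems 1.1 and 1.3].

Conversely, suppose one is given. The category $D^b(X)$ is smooth and proper. The structure sheaf of the diagonal defines a morphism $X\to M_\sigma([\mathcal O_x])$. It is injective on closed points, because distinct skyscraper sheaves are non-isomorphic stable objects. Being proper, it is finite. Its target is projective by Theorem A, so $X$ is projective. ∎

## References

[ABCH] D. Arcara, A. Bertram, I. Coskun, J. Huizenga, *The minimal model program for the Hilbert scheme of points on $\mathbb P^2$ and Bridgeland stability*, Adv. Math. 235 (2013).

[AHH] J. Alper, D. Halpern-Leistner, J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. 234 (2023).

[Al] J. Alper, *Good moduli spaces for Artin stacks*, Ann. Inst. Fourier 63 (2013).

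[ALT] A. Aravena, P. Liu, J. Tevelev, *Gepner stability conditions on hypersurface categories*, arXiv:2611.05350.

[AM] D. Arcara, E. Miles, *Projectivity of Bridgeland moduli spaces on del Pezzo surfaces of Picard rank 2*, IMRN (2017).

[AP] D. Abramovich, A. Polishchuk, *Sheaves of t-structures and valuative criteria for stable complexes*, J. Reine Angew. Math. 590 (2006).

[B+] A. Bayer, M. Lahoz, E. Macrì, H. Nuer, A. Perry, P. Stellari, *Stability conditions in families*, Publ. Math. IHÉS 133 (2021).

[BM] A. Bayer, E. Macrì, *Projectivity and birational geometry of Bridgeland moduli spaces*, J. Amer. Math. Soc. 27 (2014).

[BMS] A. Bayer, E. Macrì, P. Stellari, *The space of stability conditions on abelian threefolds, and on some Calabi–Yau threefolds*, Invent. Math. 206 (2016).

[Br] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).

[FM] O. Fujino, K. Miyamoto, *Nakai–Moishezon ampleness criterion for real line bundles*, arXiv:2101.00806.

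[HR] D. Halpern-Leistner, A.-A. Robotis, *The space of augmented stability conditions*, arXiv:2501.00710.

[Ki] A. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).

[Ko] J. Kollár, *Projectivity of complete moduli*, J. Differential Geom. 32 (1990).

[L+] C. Li, Zhiyu Liu, Ziqi Liu, E. Macrì, A. Perry, P. Stellari, X. Zhao, *Stability conditions and moduli spaces on projective families*, arXiv:2607.28411.

[Li] C. Li, *A remark on stability conditions on smooth projective varieties*, arXiv:2601.22994.

[Lie] M. Lieblich, *Moduli of complexes on a proper morphism*, J. Algebraic Geom. 15 (2006).

[MS] E. Macrì, B. Schmidt, *Lectures on Bridgeland stability*, in *Moduli of Curves*, Springer (2017).

[Mu] D. Mu, *New moduli spaces of one-dimensional sheaves on $\mathbb P^3$*, arXiv preprint (2020).

[MYY] H. Minamide, S. Yanagida, K. Yoshioka, *Some moduli spaces of Bridgeland's stability conditions*, IMRN (2014).

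[Nu] H. Nuer, *Projectivity and birational geometry of Bridgeland moduli spaces on an Enriques surface*, Proc. London Math. Soc. 113 (2016).

[SP] The Stacks Project, chapter *Divisors on Algebraic Spaces*.

[Ta] T. Tajakka, *Uhlenbeck compactification as a Bridgeland moduli space*, IMRN (2023).

[TV] B. Toën, M. Vaquié, *Moduli of objects in dg-categories*, Ann. Sci. École Norm. Sup. 40 (2007).

[VP] D. Villalobos-Paz, *Moishezon spaces and projectivity criteria*, arXiv:2105.14630.
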